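\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\const}{\mathrm{const}}

\begin{document}

\title{Expansion in Markoff--Hurwitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a theorem of Bourgain and Gamburd \cite{BG}, the Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ with respect to fixed generators of a Zariski dense subgroup of $\mathrm{SL}_2(\Z)$ are expanders for large $p$. Similar behaviour is expected of the nonlinear groups generated by Vieta involutions on varieties of Markoff type. We establish it for the Markoff--Hurwitz equation in sufficiently many variables, over every large finite field of odd order, once a polynomially small proportion of the vertices has been discarded.

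Let $F$ be a field with $q$ elements, $q$ odd. For $a\in F^\times$ and $k\in F$ let $V=V_n(a,k)$ be the set of solutions in $F^n$ of
\[
x_1^2+\dots+x_n^2=ax_1\cdots x_n+k .
\]
The Vieta involution $\sigma_i$ replaces $x_i$ by $a\prod_{j\ne i}x_j-x_i$. Joining $x$ to $\sigma_ix$ for each $i$ gives the Markoff--Hurwitz graph \cite{Ba1}, which has about $q^{n-1}$ vertices. On solutions with two or more zero coordinates the $\sigma_i$ act by sign changes, so these solutions lie in components of bounded size. We write $V'$ for the set of all other solutions. If $A$ is a set of vertices, $\partial A$ is the set of edges with exactly one end in $A$. A graph is an \emph{$\eps$-expander} if $|\partial A|\ge\eps|A|$ whenever $A$ contains at most half of its vertices.

For Markoff's equation ($n=3$, $k=0$) the graph $V'$ is connected modulo every large prime $p$, by work of Bourgain, Gamburd and Sarnak \cite{BGS2} and Chen \cite{Ch}. Its expansion was suggested in \cite{BGS1}, is supported by the computations in \cite{CL}, and remains open. For general $n$, with $k=0$ and $q=p$ large, Vyugin \cite{Vy} found a giant component, and Satake and Yamasaki \cite{SY} showed that it misses at most $19n^3p^{n-3}$ nonzero solutions. They conjecture that for fixed $n$ and $a$ the giant components are expanders \cite[\S4]{SY}. As evidence they announce, for $n=4$, an expander subgraph on $\asymp p^2$ of the $\asymp p^3$ vertices.

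Our main result, whose proof is completed in section \ref{s:main}, is as follows.

\begin{theorem}\label{t1}
Let $n\ge 25000$ and $c=10^{-8}$. There are $\eps>0$ and $q_0$, depending only on $n$, with the following property. For every odd $q\ge q_0$, every $a\in F^\times$ and every $k\in F$, one can delete at most $|V'|^{1-c}$ vertices from $V'$ so that the graph induced on the rest is an $\eps$-expander.
\end{theorem}

In particular, any two of the retained solutions are joined by $O_n(\log q)$ Vieta involutions, which is the best possible order. When $c(n-1)>2$ it also follows that the largest component of $V$ misses $(\binom n2+o(1))q^{n-3}$ vertices.

Theorem \ref{t1} proves the conjecture of \cite{SY} for large $n$ up to the deleted vertices. We do not exclude badly connected sets among those vertices, and we prove nothing for small $n$. The proof uses compactness and gives no value for $\eps$.

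We deduce Theorem \ref{t1} from a spectral gap for functions that are not too concentrated, which is proved in section \ref{s:gap}. Put $m=2^{12}$ and $n_0=6(m+2)=24588$. Norms of functions are $\ell^2$ norms for counting measure.

\begin{theorem}\label{t2}
Let $n\ge n_0$. There are $\eps>0$ and $q_0$, depending only on $n$, such that for all odd $q\ge q_0$, all $a\in F^\times$, $k\in F$, and all $f:V\to\mathbb C$ of mean zero with $\max|f|^2\le q^{1/250}|V|^{-1}\|f\|^2$, we have
\[
\max_i\|f\circ\sigma_i-f\|\ge\eps\|f\| .
\]
\end{theorem}

In the linear case one concludes from the high multiplicity of eigenvalues, as in \cite{SX}. No such multiplicity is known here. Property (T), which yields the nonlinear expanders of Caprace and Kassabov \cite{CK}, is not available either, since the $\sigma_i$ generate a virtually free group of automorphisms of affine space. We use instead the fact that the coordinates interact only through
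\[
P(x)=ax_1\cdots x_n .
\]
Words in many involutions are much more numerous than their degrees are large, so a random word spreads out the value of $P$ (section \ref{s:flat}). It follows that the restrictions of an almost invariant function to different level sets of $P$ differ by unitary operators acting on a prescribed block of coordinates (section \ref{s:dec}). Three disjoint blocks force these operators to generate an abelian group (section \ref{s:grp}). Invariance under $\sigma_i$ then becomes a functional equation, which we solve in section \ref{s:fe}. The reduction to an abelian group of invariants is analogous to the theorem of Conway and Parker on braid orbits of long tuples; see \cite{FV}.

\section{Charges and resampling}\label{s:ch}

From now on $n\ge n_0$ is fixed, $q\to\infty$, and implied constants depend only on $n$. Functions on $V$ are extended by zero to $F^n$. We write $g\approx g'$ for $\|g-g'\|=o(1)$, and $1_X$ also denotes multiplication by the indicator of $X$.

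If $x_i=\xi\ne0$ and $\sigma_ix$ has $i$-th coordinate $\eta$, then
\begin{equation}\label{flip}
P(x)=\xi(\xi+\eta),\qquad P(\sigma_ix)=\eta(\xi+\eta)=P(x)^2\xi^{-2}-P(x).
\end{equation}

The \emph{charge} of $z\in(F^\times)^I$ is $(\prod z_i,\sum z_i^2)\in F^\times\times F$. If $\chi$ is a multiplicative and $e$ an additive character, not both trivial, then $|\sum_{\xi\ne0}\chi(\xi)e(\xi^2)|\le2\sqrt q$ by the evaluation of Gauss sums. By Fourier inversion, when $|I|\ge5$ each charge is taken by
\begin{equation}\label{equi}
q^{|I|-2}\bigl(1+O(q^{-1/2})\bigr)
\end{equation}
points $z$. Let $V^*=\{x\in V:P(x)\neq0\}$. A point of $(F^\times)^n$ lies on $V$ and has $P=t$ exactly when its charge is $(t/a,t+k)$. Hence, if $I\subset\{1,\dots,n\}$ omits at least five indices, then for $z\in(F^\times)^I$ and $t\ne0$
\begin{equation}\label{equi2}
\#\{x\in V^*:x_I=z,\ P(x)=t\}=q^{n-|I|-2}\bigl(1+O(q^{-1/2})\bigr).
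\end{equation}
Also $|V\setminus V^*|\ll q^{n-2}$.

Call a sequence of functions $f$, with $q\to\infty$ and $a,k$ varying arbitrarily, \emph{almost invariant} if $f$ is supported on $V^*$ and
\begin{equation}\label{ai}
\|f\|=1+o(1),\qquad |f|^2\le q^{1/250}|V|^{-1},\qquad f\circ\sigma_i\approx f\quad(1\le i\le n).
\end{equation}
We fix such a sequence. Our aim is to show that $f$ is close to a constant.

Let $\Pi_I$ be the orthogonal projection in $\ell^2(V^*)$ which averages over the $x_I$ of given charge, the other coordinates being fixed. Suppose that $\Pi_If\approx f$ whenever $|I|=6$, and put $I_j=\{j,\dots,j+5\}$. The operator $\Pi_{I_1}\cdots\Pi_{I_{n-5}}$ resamples these windows in turn. For $j\le n-6$, step $j$ gives $x_j$ its final value. By \eqref{equi} this value is uniform on $F^\times$ up to a factor $1+O(q^{-1/2})$, whatever happened before. The last step is uniform on the possible completions. So the kernel of this operator agrees, up to a factor $1+O(q^{-1/2})$, with that of averaging over the level sets of $P$. Therefore $f\approx h(P)1_{V^*}$ for some $h:F^\times\to\mathbb C$.

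Let $\chi$ be the quadratic character. If $t$, $t'$ and $t+t'$ are nonzero, then by \eqref{flip} and \eqref{equi2} there are $(1+\chi(t+t'))q^{n-3}(1+o(1))$ points of $V^*$ with $P(x)=t$ and $P(\sigma_1x)=t'$. Thus
\[
q^{n-3}\sum_{t+t'\ne0}(1+\chi(t+t'))\,|h(t)-h(t')|^2=o(1).
\]
The matrix $\chi(t+t')$ has norm at most $\sqrt q$ and row sums $O(1)$. So the sum equals $(2q+O(\sqrt q))\sum_t|h(t)-\bar h|^2$, where $\bar h$ is the mean of $h$. This gives the following criterion.

\begin{lemma}\label{l:res}
If $\Pi_If\approx f$ for all $I$ with $|I|=6$, then $f$ is within $o(1)$ of a multiple of $1_{V^*}$.
\end{lemma}

\section{Degree growth and flat projections}\label{s:flat}

On $Y=F\times F^m$, with coordinates $(b,z_1,\dots,z_m)$, put $P=bz_1\cdots z_m$ and let $\sigma_i$ replace $z_i$ by $b\prod_{j\ne i}z_j-z_i$. A word $w=\sigma_{i_\ell}\cdots\sigma_{i_1}$ is reduced if adjacent letters differ. We claim that for reduced $w$ the polynomials $P\circ w$ are distinct, and that $\deg P\circ w\le2^\ell(m+1)$. The linearization used here is the one behind Baragar's count of integral solutions \cite{Ba2}.

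Apply the letters one at a time. The coordinate changed last has larger degree than any other. Hence in $b\prod_{j\ne i}z_j-z_i$ the product always has larger degree than the term subtracted, and this holds at the first step too. So $P\circ w$ has a single monomial of top degree, found by dropping the subtracted terms, and each letter at most doubles the degree of $P$. The exponents $(c_1,\dots,c_m)$ of the $z_j$ in this monomial are obtained from $(1,\dots,1)$ by applying, for $i=i_\ell,\dots,i_1$, the rule
\[
c_j\mapsto c_j+c_i\quad(j\ne i),\qquad c_i\mapsto0 .
\]
If $\ell\ge1$, the only zero entry is at $i_1$. If $\ell=1$, the other entries are all equal. If $\ell\ge2$, they have a unique minimum, which is the previous value of $c_{i_1}$. The last application of the rule can therefore be undone, and the exponents determine $w$. This proves the claim.

Let $\ell=\lceil\frac1{10}\log_2q\rceil$, and let $w,w'$ be independent uniformly random words of length $\ell$, not necessarily reduced. A word of length $2\ell$ which reduces to the empty word is determined by the $\ell$ positions at which the reduced length increases and the letters there. So $w$ and $w'$ have the same reduced form with probability at most $(4/m)^\ell\le1/q$. For $y\in Y$ let $r(y)$ be the probability that $P(w'w^{-1}y)=P(y)$. Substituting $wy$ for $y$ and using the Schwartz--Zippel lemma, we get
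\[
\E_{y\in Y}\,r(y)\le q^{-1}+2^\ell(m+1)q^{-1}\ll q^{-0.9}.
\]
Thus $G=\{y:r(y)\le q^{-0.895}\}$ omits a proportion $O(q^{-1/200})$ of $Y$.

Let $T=\frac1m\sum\sigma_i$ act on $\ell^2(Y)$, let $T_+$ be its spectral projection for $[0.99,1]$, and put $R=1_GT_+$. For large $q$ we have $T_+\le0.99^{-2\ell}T^{2\ell}\le q^{0.005}T^{2\ell}$. The restriction of the symmetric matrix $T^{2\ell}$ to $G\cap\{P=t\}$ has nonnegative entries and row sums at most $q^{-0.895}$. Hence
\begin{equation}\label{R}
\|1_{P=t}R\|^2\le q^{-0.89}\qquad(t\in F).
\end{equation}

We return to $F^n$. An operator on $\ell^2(F^n)$ is \emph{local to} a set $B$ of indices if it acts separately on each fibre $\{x_{B^c}=\const\}$, by a matrix which depends only on $\prod_{j\notin B}x_j$. These operators form a $*$-algebra. It contains the $\sigma_i$ with $i\in B$, the functions of $(x_B,P)$, and the operators local to subsets of $B$.

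Let $B=B_0\cup\{i\}$, where $|B_0|=m$ and $i\notin B_0$. Taking $z=x_{B_0}$ and $b=a\prod_{j\notin B_0}x_j$, we regard $R$ as an operator local to $B_0$. It still satisfies \eqref{R}. We have $\|f-T_+f\|\le100\|f-Tf\|=o(1)$. By \eqref{equi2} and \eqref{ai}, $\|f-1_Gf\|^2\ll q^{1/250-1/200}$. So $Rf\approx f$, and consequently
\[
S=1_{P\ne0}\,R\,\sigma_i\,1_{x_i\ne0}\,R\quad\text{satisfies}\quad Sf\approx f .
\]
When $x_i\ne0$, the $i$-th coordinate of $\sigma_ix$ equals $\xi$ exactly when $P=x_i(x_i+\xi)$. As $R$ commutes with functions of $x_i$, \eqref{R} gives $\|1_{x_i=\xi}\sigma_i1_{x_i\ne0}R\|^2\le q^{-0.89}$. A second application of \eqref{R} gives
\[
\|1_{x_i=\xi}1_{P=t}S\|^2\le q^{-1.78}.
\]
For $t\ne0$ let $E^{(t)}$ be the spectral projection of $1_{P=t}SS^*1_{P=t}$ for $[q^{-1.01},\infty)$, and put $E=\sum_{t\ne0}E^{(t)}$. Since $E^{(t)}\le q^{1.01}1_{P=t}SS^*1_{P=t}$, we have $\|1_{x_i=\xi}E\|^2\le q^{-0.77}$. Also
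\[
\|(1-E)Sf\|^2=\sum_{t\ne0}\|(1-E^{(t)})1_{P=t}Sf\|^2\le q^{-0.01}\|f\|^2 .
\]
We record what has been obtained.

\begin{lemma}\label{l:flat}
Let $|B|=m+1$ and $i\in B$. There is an orthogonal projection $E$, local to $B$ and commuting with functions of $P$, such that $E1_{P=0}=0$, $Ef\approx f$, and $\|E1_{x_i=\xi}E\|\le q^{-0.77}$ for all $\xi\in F$.
\end{lemma}

\section{Decoupling the product}\label{s:dec}

We now compare the functions $f_t=q^{1/2}1_{P=t}f$ for different $t\in F$. The estimate below is of the kind used for two-source extractors with quantum side information; compare \cite{KK}.

Let $D=B_1\cup B_2$ be a union of two disjoint sets of $m+1$ indices. Choose $i_1\in B_1$ and $i_2\in B_2$, and let $E_1,E_2$ be given by Lemma \ref{l:flat}. Define positive operators $\rho_t$ on $\ell^2(F^{D^c})$ by the kernels
\[
\rho_t(y,y')=\sum_{z\in F^D}f_t(z,y)\overline{f_t(z,y')},
\]
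and put $\bar\rho=\E_t\rho_t$. We shall show that, in trace norm,
\begin{equation}\label{dec}
\E_{t\in F}\|\rho_t-\bar\rho\|_1=o(1).
\end{equation}

Since $f_0=0$, these kernels vanish unless $\prod y_j=\prod y_j'$. So the contractions $M_t=\operatorname{sgn}(\rho_t-\bar\rho)$ commute with functions of this product. Acting on $\ell^2(F^n)$, they therefore commute with every operator local to $D$. The left side of \eqref{dec} equals
\[
\Bigl\langle\sum_tM_t(1_{P=t}-q^{-1})f,f\Bigr\rangle ,
\]
and the operator here has norm at most $2$. Conjugating it by a product of $\sigma_{i_1}$ and $\sigma_{i_2}$, we may replace $P$ by $Q=P\circ\sigma_{i_2}\circ\sigma_{i_1}$ at a cost $o(1)$.

Each of $E_1,E_2$ preserves the three products of the coordinates in $B_1$, $B_2$ and $D^c$, and vanishes where one of them is zero. Once these products are fixed, $E_1$ and $E_2$ act on different tensor factors. So $E=E_1E_2$ is an orthogonal projection, and we may replace $f$ by $g=Ef$. Note that $\sum_tE1_{Q=t}g=g$. By Cauchy--Schwarz,
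\[
\Bigl|\sum_t\langle M_t(E1_{Q=t}g-q^{-1}g),g\rangle\Bigr|^2\le\|g\|^2\,\Xi,
\qquad \Xi=q\sum_t\|E1_{Q=t}g\|^2-\|g\|^2 .
\]
It suffices to show that $\Xi\ll q^{-0.04}\|g\|^2$ for every $g$ in the range of $E$. All the operators involved commute with functions of $P$, so we may work on one level set $P=\tau\ne0$.

There, by \eqref{flip}, $Q=s^2r-s$, where $s=\tau^2x_{i_1}^{-2}-\tau$ and $r=x_{i_2}^{-2}$. Let $1_s$ and $1_r$ be the indicators of the level sets of these two functions, and put $\sA_s=E_11_sE_1$ and $\sB_r=E_21_rE_2$. These are positive operators of norm at most $\kappa=2q^{-0.77}$, with sums $E_1$ and $E_2$. Every $\sA_s$ commutes with every $\sB_r$, and $E1_s1_rE=\sA_s\sB_r$. Hence
\begin{equation}\label{Xi}
\Xi=\sum_{s,s',r,r'}\bigl(q\,1_{s^2r-s=s'^2r'-s'}-1\bigr)\langle\sA_{s'}\sA_sg,\sB_r\sB_{r'}g\rangle .
\end{equation}
From $\sum\sA_s^2\le\kappa$ we get $\sum_{s,s'}\|\sA_{s'}\sA_sg\|^2\le\kappa^2\|g\|^2$, and likewise for the $\sB_r$.

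For $s\ne s'$ the equation $s^2r-s'^2r'=s-s'$ defines a line in the $(r,r')$-plane. The line determines the ratio $s:s'$ up to sign, and then $(s,s')$ itself, so each line occurs at most twice. Let $\mathsf I$ be the incidence matrix of lines and points in $F^2$, and let $\mathsf J$ denote a matrix of ones. Then $\mathsf N=\mathsf I-\mathsf J/q$ satisfies $\mathsf N^*\mathsf N=q-\mathsf J/q$, so $\|\mathsf N\|=\sqrt q$; this is the bound used in \cite{Vi}. The terms with $s\ne s'$ in \eqref{Xi} thus contribute at most $\sqrt2\,q^{3/2}\kappa^2\|g\|^2$.

The terms with $s=s'\ne0$ contribute
\[
\Bigl\langle\sum_{s\ne0}\sA_s^2g,\Bigl(q\sum_r\sB_r^2-1\Bigr)g\Bigr\rangle\ll q\kappa^2\|g\|^2,
\]
and those with $s=s'=0$ contribute $(q-1)\|\sA_0g\|^2\le q\kappa^2\|g\|^2$. Since $q^{3/2}\kappa^2=4q^{-0.04}$, this proves \eqref{dec}.

Suppose that $\phi,\phi'\in\ell^2(F^D)\otimes\ell^2(F^{D^c})$ give rise to $\rho,\rho'$ as above. By Uhlmann's theorem \cite{Uh} and the Powers--St{\o}rmer inequality \cite{PS}, as $U$ runs over the unitary group of $\ell^2(F^D)$,
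\[
\min_U\|U\phi-\phi'\|^2\le\|\rho^{1/2}-\rho'^{1/2}\|_{\mathrm{HS}}^2\le\|\rho-\rho'\|_1 .
\]
By \eqref{dec} there is a $t_0$ with $\E_t\|\rho_t-\rho_{t_0}\|_1=o(1)$, and one $t_0$ serves for three given sets $D$. Taking now $g=f_{t_0}$, we arrive at the following.

\begin{prop}\label{p:dec}
Let $D_1,D_2,D_3$ be sets of $2(m+1)$ indices. There are $g\in\ell^2(F^n)$ and unitary operators $U_j(t)$ on $\ell^2(F^{D_j})$ such that
\[
\E_{t\in F}\|f_t-U_j(t)g\|^2=o(1)\qquad(j=1,2,3).
\]
\end{prop}

\section{An abelian group of invariants}\label{s:grp}

Fix a set $I$ of six indices, say $I=\{1,\dots,6\}$. As $n\ge n_0$, we may apply Proposition \ref{p:dec} with $I,D_1,D_2,D_3$ pairwise disjoint. For $x\in F^6$ define vectors in $\ell^2(F^{I^c})$ by $f_{x,t}=q^3f_t(x,\cdot)$ and $g_x=q^3g(x,\cdot)$. Then
\begin{equation}\label{fU}
\E_{x,t}\|f_{x,t}-U_j(t)g_x\|^2=o(1).
\end{equation}
Write $(\xi,x')$ for the point of $F^6$ with $i$-th coordinate $\xi$ and other coordinates $x'$. By \eqref{flip}, the relation $f\circ\sigma_i\approx f$ gives
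\begin{equation}\label{fflip}
\E_{\xi,\eta\ne0}\,\E_{x'}\bigl\|f_{(\xi,x'),\,\xi(\xi+\eta)}-f_{(\eta,x'),\,\eta(\xi+\eta)}\bigr\|^2=o(1).
\end{equation}
These two estimates show that $\|g_x\|$ changes by $o(1)$ in mean square when one coordinate of $x\in(F^\times)^6$ is resampled. So it is nearly constant, and
\begin{equation}\label{norms}
\E_{x,t}\bigl(\|f_{x,t}\|-1\bigr)^2=o(1).
\end{equation}

We pass to the limit along a nonprincipal ultrafilter. Let $K$ be the ultraproduct of the fields $F$. Ultraproducts of sets or maps are called internal. Normalized counting measure induces the Loeb measure on $K^d$, for which a set is null if it lies in internal sets of arbitrarily small measure. We use three standard facts about it.

First, Fubini's theorem holds: a measurable set is null if and only if almost all of its sections are null (see \cite{ES}). Second, the preimage of a null set under a dominant rational map is null, as one sees by counting points in the fibres. Third, we have Weil's bound \cite[Theorem 11.23]{IK}: if $\chi$ has order $d>1$ and the polynomial $h$ has $r$ distinct roots and is not a constant times a $d$-th power, then $|\sum_x\chi(h(x))|\le(r-1)\sqrt q$. Writing $K^{(d)}$ for the group of nonzero $d$-th powers, this implies:
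\begin{itemize}
\item[(W)] If $h_1,\dots,h_r\in K[x]$ are nonconstant, squarefree and pairwise coprime, then the $x$ for which each $h_i(x)$ lies in a prescribed coset of $K^{(d)}$ form a set of positive measure.
\end{itemize}

For almost all $(x,t)\in K^7$, both $f_{x,t}$ and $g_x$ define unit vectors in the ultraproduct of the Hilbert spaces $\ell^2(F^{I^c})$. The ultraproducts $\cU_j$ of the unitary groups of $\ell^2(F^{D_j})$ act on this space and commute with one another. By \eqref{fU} and \eqref{fflip}, almost everywhere
\begin{gather}
f_{x,t}=U_1(t)g_x=U_2(t)g_x=U_3(t)g_x,\label{lim1}\\
U_1(\xi(\xi+\eta))\,g_{(\xi,x')}=U_1(\eta(\xi+\eta))\,g_{(\eta,x')}.\label{lim2}
\end{gather}
By Fubini we can fix $x^0\in(K^\times)^6$ with two properties. Relation \eqref{lim1} holds at $(x^0,t)$ for almost all $t$. For almost all $x$, relation \eqref{lim2} holds at each of the six steps in which $x^0$ is changed into $x$ one coordinate at a time. Put
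\[
\Omega=g_{x^0},\qquad\cG=\cU_1\Omega\cap\cU_2\Omega\cap\cU_3\Omega .
\]

The set $\cG$ is an abelian group. The use of a third factor to force commutativity is familiar from multi-prover games \cite{KKMTV}. Let $v=W_j\Omega$ and $v'=W_j'\Omega$, with $W_j,W_j'\in\cU_j$ for $j=1,2,3$. For $j\ne l$ we have $W_jv'=W_jW_l'\Omega=W_l'v$. As there are three indices, all six vectors $W_jv'$ and $W_l'v$ coincide. Call this vector $v+v'$. It lies in $\cG$, is independent of the choices, and is symmetric in $v$ and $v'$. Also $(v+v')+v''=W_1W_1'v''=v+(v'+v'')$. The zero element is $\Omega$, and $-v=W_1^{-1}\Omega=W_2^{-1}\Omega=W_3^{-1}\Omega$.

Call $h:K^d\to\cG$ \emph{measurable} if $h(y)=W(y)\Omega$ almost everywhere for some internal $W:K^d\to\cU_1$. Measurable functions include the constants. They are closed under sums, differences, dominant rational substitutions, and patching along internal sets. Their zero sets are Loeb measurable, so Fubini's theorem applies to identities between them.

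For almost all $t$ we have $u(t):=U_1(t)\Omega\in\cG$, and $U_1(t)$ acts on $\cG$ as translation by $u(t)$. Put
\[
\psi_i(\eta)=u(\eta(x_i^0+\eta))-u(x_i^0(x_i^0+\eta)).
\]
The six instances of \eqref{lim2} give $g_x=-\sum\psi_i(x_i)\in\cG$ for almost all $x$. Inserting this into \eqref{lim1} and \eqref{lim2} yields the next statement.

\begin{prop}\label{p:grp}
There are measurable $u,\psi_1,\dots,\psi_6:K\to\cG$ such that $f_{x,t}=u(t)-\sum_i\psi_i(x_i)$ for almost all $(x,t)$, and such that each $\psi=\psi_i$ satisfies
\begin{equation}\label{FE}
\psi(x)-\psi(y)=u(x(x+y))-u(y(x+y))
\end{equation}
for almost all $(x,y)\in K^2$.
\end{prop}

\section{Solution of the functional equation}\label{s:fe}

If $\alpha:K\to\cG$ and $\beta:K^\times\to\cG$ are homomorphisms, then $\psi(x)=\alpha(x^2)+\beta(x)$ and $u=\alpha+\beta$ satisfy \eqref{FE}. We show that, up to constants, there are no other measurable solutions.

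Let $\cM$ be the group of measurable functions $K^\times\to\cG$ modulo null sets. It is a module over the group ring $\Z[K^\times]$, with $([s]h)(\lambda)=h(s\lambda)$. Let $\cS\subset\cM^2$ be the group of solutions $(\psi,u)$ of \eqref{FE}. An element $s\in K^\times$ acts on $\cS$ by $(\psi,u)\mapsto([s]\psi,[s^2]u)$. Let $\cS_1$ consist of the solutions of the form $(\beta+\const,\beta+\const)$.

\subsection{The additive part}
Put $\Delta_s=[s^{12}]-1$. We shall use the following remark twice.
\begin{itemize}
\item[(V)] Let $p$ be a monic polynomial of degree $d\le4$ over $\Z[K^\times]$, and let $y,s\in K^\times$ and $h\in\cM$. If $p([ys^j])h=0$ for $0\le j\le d$, then $\Delta_s^{10}h=0$.
\end{itemize}
Indeed, by Cramer's rule the Vandermonde determinant of the $[ys^j]$ kills $h$. Up to a unit it is a product of at most ten factors $[s^i]-1$ with $1\le i\le4$, and each of these divides $\Delta_s$.

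Let $(\psi,u)\in\cS$ and $v(\lambda)=u(\lambda^2)$. For $\tau$ outside a null set $N$, equation \eqref{FE} holds at $(\lambda,\tau\lambda)$ for almost all $\lambda$. Call $(x,y,z)\in(K^\times)^3$ \emph{admissible} if $x^2+y^2=z^2$ and $y^2/x^2\notin N$. Write $X=[x]$, $Y=[y]$, and so on. For an admissible triple, \eqref{FE} at $(\lambda x^2,\lambda y^2)$ reads
\begin{equation}\label{py}
(X-Y)\bigl((X+Y)\psi-Zv\bigr)=0 .
\end{equation}
Fix one admissible triple $(x_0,y_0,z_0)$, and put $b=X_0-Y_0$ and $e=(X_0+Y_0)Z_0^{-1}$. Then $bv=eb\psi$. So for every admissible triple
\begin{equation}\label{py2}
(X-Y)(X+Y-eZ)\,b\psi=0 .
\end{equation}

Let $x,w,s\in K^\times$. Suppose that $y$ is such that, for some $z,z',r$, the triples
\[
(x,y,z),\qquad(z,w,r),\qquad(w,y,z'),\qquad(z',x,r)
\]
are admissible. Apart from a null set, this asks that $y^2+x^2$, $y^2+w^2$ and $y^2+x^2+w^2$ be squares. By (W) it can be arranged for $y,ys,\dots,ys^4$ simultaneously. Multiply \eqref{py2} for the second triple by $e^2(X-Y)$, and use the first triple to replace $eZ$ by $X+Y$. Treat the other two triples in the same way. We get
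\begin{align}
(X-Y)(X+Y-eW)(X+Y+eW-e^2R)\,b\psi&=0,\notag\\
(W-Y)(W+Y-eX)(W+Y+eX-e^2R)\,b\psi&=0.\label{py3}
\end{align}
Eliminating $R$, we find that
\[
(Y-X)(Y-W)(Y+X-eW)(Y+W-eX)
\]
kills $(e-1)(W-X)b\psi$. This polynomial is monic of degree four in $Y$. Taking $x=1$ and $w=s^{12}$, we conclude from (V) that $e$ acts as the identity on $\psi'=\Delta_s^{11}b\psi$.

Next let $x,y,z\in K^\times$ be any solution of $x^2+y^2=z^2$. Choose $w$ so that the last three triples above are admissible for some $z',r$. Again this can be arranged for $w,ws,ws^2,ws^3$ simultaneously. Relation \eqref{py3} used only the last two triples. Together with \eqref{py2} for $(z,w,r)$ it gives
\[
(W-Y)(W+Y-X)(W+Y+X-R)\psi'=0=(Z-W)(Z+W-R)\psi' .
\]
So the monic cubic $(W-Z)(W-Y)(W+Y-X)$ kills $(X+Y-Z)\psi'$. By (V), the element $\cD=\Delta_s^{21}b$ satisfies
\[
\cD\psi=\cD v,\qquad(X+Y-Z)\cD v=0\quad\text{whenever }x^2+y^2=z^2 .
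\]
We can write $\cD v(\lambda)=\phi(\lambda^2)$, where $\phi\in\cM$ is an integer combination of dilates of $u$. By Fubini, $\phi(\xi)+\phi(\eta)=\phi(\xi+\eta)$ for almost all $(\xi,\eta)$ with $\xi,\eta,\xi+\eta\in K^{(2)}$.

We extend $\phi$ from the squares to a homomorphism. For $d\in K$ let $T_d=\{\xi:\xi,\xi+d\in K^{(2)}\}$. For almost all $\xi,\zeta\in T_d$ with $\zeta-\xi\in K^{(2)}$,
\[
\phi(\zeta+d)-\phi(\xi+d)=\phi(\zeta-\xi)=\phi(\zeta)-\phi(\xi).
\]
By (W), any two values of $\xi$ share a set of such $\zeta$ of positive measure. So $\phi(\xi+d)-\phi(\xi)$ equals a constant $\alpha(d)$ for almost all $\xi\in T_d$. Choosing $\xi$ with $\xi$, $\xi+d$ and $\xi+d+d'$ all squares shows that $\alpha$ is additive. We have $\alpha=\phi$ almost everywhere on $K^{(2)}$. Writing a fixed nonsquare as $\nu_1^2+\nu_2^2$, we have $\alpha((\nu_1^2+\nu_2^2)\xi)=\phi(\nu_1^2\xi)+\phi(\nu_2^2\xi)$ for almost all squares $\xi$. So $\alpha$ is measurable, and
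\begin{equation}\label{Dpsi}
\cD\psi(\lambda)=\alpha(\lambda^2).
\end{equation}

For any additive $\alpha'$, the element $\cD$ takes $\alpha'(\lambda^2)$ to $\alpha'(\mu\lambda^2)$, where $\mu=(s^{24}-1)^{21}(x_0^2-y_0^2)$. Fix one choice $\cD_0$ with $\mu_0\ne0$. Let $\alpha$ be given by \eqref{Dpsi} for $\cD_0$, and put $\alpha_0(\xi)=\alpha(\xi/\mu_0)$. After subtracting the solution $(\alpha_0(\lambda^2),\alpha_0)$ from $(\psi,u)$, we have $\cD_0\psi=0$.

Apply \eqref{Dpsi} to this new solution, with any choice of $\cD$. The function $\cD\psi=\alpha'(\lambda^2)$ is killed by $\cD_0$, so $\alpha'(\mu_0\lambda^2)=0$ for almost all $\lambda$. Every element of $K$ is a difference of two such values $\mu_0\lambda^2$, so $\alpha'=0$. Thus $\Delta_s^{21}\psi$ is fixed by $[y_0/x_0]$ for every admissible triple. These ratios generate $K^\times$ by (W), so $\Delta_s^{22}\psi=0$.

Finally, if $(0,u')\in\cS$, then $u'(\xi)=u'(\eta)$ for almost all pairs with $\xi+\eta\in K^{(2)}$, so $u'$ is constant by (W). Our new solution $\theta=(\psi,u)$ therefore satisfies
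\begin{equation}\label{unip}
(h-1)^{23}\theta=0\qquad\text{for all }h\in K^{(12)},
\end{equation}
where $h-1$ is understood as an operator on $\cS$.

\subsection{The multiplicative part}
We show that \eqref{unip} implies $\theta\in\cS_1$. The first step is a polarization, as in \cite{Dj}. Let $\Lambda$ be the quotient of $\Z[h_0^{\pm1},\dots,h_{23}^{\pm1}]$ by the relations $(h-1)^{23}=0$ for all monomials $h$. In $\Lambda\otimes\mathbb Q$ every integer combination of the $\log h_i$ has vanishing $23$rd power, so $\prod_{i=1}^{23}\log h_i=0$. Hence $\prod_{i=1}^{23}(h_i-1)$ is killed in $\Lambda$ by some integer $d_0\ge1$. For $d=23!\,d_0$ the binomial theorem gives $h_0^d-1\in d_0\Lambda$. It follows that any product of $24$ operators $h-1$ with $h\in K^{(12d)}$ kills $\theta$. By descending induction on the number of factors, it is enough to prove:
\begin{itemize}
\item[($*$)] If $\theta=(\psi,u)\in\cS$ and $(h-1)\theta\in\cS_1$ for all $h\in K^{(12d)}$, then $\theta\in\cS_1$.
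\end{itemize}

Let $H=K^{(24d)}$. For $s\in H$ the hypothesis gives $([s]-1)u=\gamma_s+\const$, with a unique homomorphism $\gamma_s:K^\times\to\cG$. By uniqueness $\gamma_{ss'}=\gamma_s+\gamma_{s'}$. We claim that all the $\gamma_s$ vanish.

For almost all $s$, equation \eqref{FE} holds almost everywhere on the line $x+y=s$. Take two such elements $s_1\ne s_2$ of $H$. By (W) there are two more, $s_3$ and $s_4$, with $s_1+s_3=s_2+s_4$ and $s_4\ne s_1$. Put
\[
x_1=x,\qquad x_2=s_1-x,\qquad x_3=s_2-s_1+x,\qquad x_4=s_4-x ,
\]
so that $x_i+x_{i+1}=s_i$, with indices modulo $4$. Adding \eqref{FE} for these four pairs gives $\sum_i(u(s_ix_i)-u(s_{i-1}x_i))=0$. Hence
\[
\sum_i(\gamma_{s_i}-\gamma_{s_{i-1}})(x_i)=\const\qquad\text{for almost all }x .
\]
The four linear polynomials $x_i$ have distinct roots. By Weil's bound, every nontrivial character of $(F^\times)^4$ has mean $O(q^{-1/2})$ on the corresponding curve. So the product of nine independent points of the curve is uniform on $(F^\times)^4$ up to a factor $1+O(q^{-1/2})$. The homomorphism $(K^\times)^4\to\cG$ displayed above is therefore constant almost everywhere, and hence zero. In particular $\gamma_{s_1}=\gamma_{s_2}$. So $s\mapsto\gamma_s$ is a homomorphism which is constant almost everywhere on $H$, and the claim follows.

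Thus $([s]-1)u$ is constant for $s\in H$. By \eqref{FE} and Fubini,
\[
u(zx)-\psi(x)=u(zy)-\psi(y)
\]
for almost all $(x,y,z)$ with $x+y\in zH$. By (W), any two values of $x$ share a set of such $y$ of positive measure. So $[z]u-\psi$ is constant for almost all $z$. Every $s\in K^\times$ is a ratio of two such $z$, so $([s]-1)u$ is a constant $\beta(s)$, and $\beta$ is a homomorphism. By Fubini there is a $\lambda_0$ such that $u(s\lambda)-u(\lambda)=u(s\lambda_0)-u(\lambda_0)$ for almost all $(s,\lambda)$. Hence $u=\beta+\const$, and then $\psi=\beta+\const$. This proves ($*$). Restoring the additive part, we have the classification.

\begin{prop}\label{p:fe}
If $(\psi,u)$ is a measurable solution of \eqref{FE}, then there are homomorphisms $\alpha:K\to\cG$ and $\beta:K^\times\to\cG$ such that $\psi(x)=\alpha(x^2)+\beta(x)+\const$ almost everywhere.
\end{prop}

\section{Proof of Theorem \ref{t2}}\label{s:gap}

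Suppose the theorem is false. Then there is a sequence of unit vectors of mean zero, with $q\to\infty$, satisfying the last two conditions in \eqref{ai}. Their mass outside $V^*$ is $O(q^{1/250-1})$. Restricting them to $V^*$ gives an almost invariant sequence $f$ with $\langle f,1_{V^*}\rangle=o(\|1_{V^*}\|)$. We fix a nonprincipal ultrafilter and take all limits along it.

Let $|I|=6$. The functions $\psi_i$ of Proposition \ref{p:grp} satisfy \eqref{FE} with the same $u$, so they differ by constants. By Proposition \ref{p:fe}, for $(x,t)$ outside a null set,
\[
f_{x,t}=u(t)-\alpha\Bigl(\sum x_i^2\Bigr)-\beta\Bigl(\prod x_i\Bigr)+\const .
\]
The right side depends on $x$ only through its charge.

Back in the finite fields, choose $(x,t)$ uniformly in $(F^\times)^7$, and choose $x'$ uniformly among the points with the same charge as $x$. Then $(x',t)$ is uniform as well. The null set above lies in internal sets of arbitrarily small measure, so $\|f_{x,t}-f_{x',t}\|$ tends to zero in probability. By \eqref{norms} it tends to zero in mean square. This mean square is $(2+o(1))\|f-\Pi_If\|^2$, so $\Pi_If\approx f$.

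This holds for each of the finitely many $I$. By Lemma \ref{l:res}, $f$ is close to a multiple of $1_{V^*}$, which is a contradiction. \qed

\section{Proof of Theorem \ref{t1}}\label{s:main}

\subsection{Extracting an expander}
Suppose that a graph has $N$ vertices, that $1\le L\le N/10$, and that $|\partial A|\ge\eps|A|$ whenever $L\le|A|\le N/2$. Then deleting fewer than $L$ vertices leaves an $\eps/2$-expander.

To see this, delete a largest set $A_0$ with $|A_0|<L$ and $|\partial A_0|\le\frac\eps2|A_0|$. Suppose that a set $A$ violated expansion in the remaining graph. Then $A_1=A\cup A_0$ would satisfy $|\partial A_1|<\frac\eps2|A_1|$, and so $L\le|A_1|\le\frac35N$. The smaller of $A_1$ and its complement would have at least $\max(L,\frac23|A_1|)$ elements, contrary to the hypothesis.

Put $\delta=q^{-1/250}$. Theorem \ref{t2}, applied to $1_A-|A|/|V|$, gives $|\partial A|\gg|A|$ for $\delta|V|\le|A|\le|V|/2$. So every $V_n(a,k)$ with $n\ge n_0$ contains an induced expander omitting a proportion at most $\delta$ of its vertices, with a constant depending only on $n$. We call such a subgraph a \emph{core}.

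\subsection{Reducing the exceptional set}
Call a set $\cL\subset V$ \emph{linked} if $\min(|\cL\cap A|,|\cL\setminus A|)\ll|\partial A|$ for all $A\subset V$, uniformly in $q,a,k$. We first construct linked sets which fill most of every level set $P=t\ne0$.

Choose cores $\cC(a,k)\subset V_{n_0}(a,k)$ as follows. For $k=0$, and for $k_0$ in a set of representatives of the two square classes, the choice is arbitrary. For any other $k$ choose $\lambda$ with $k=\lambda^2k_0$, and transport the cores by $x\mapsto\lambda x$. This map is a graph isomorphism from $V_{n_0}(a,k_0)$ to $V_{n_0}(\lambda^{2-n_0}a,k)$, and it multiplies $P$ by $\lambda^2$. As $k$ varies in a square class, the level sets $P=t$ come from distinct level sets for $k_0$. Hence for every $t\ne0$
\begin{equation}\label{avg}
\sum_{a\ne0}\sum_k\#\{x\in V_{n_0}(a,k)\setminus\cC(a,k):P(x)=t\}\ll\delta q^{n_0}.
\end{equation}

Let $n_1=n_0+5$, and let $\cC$ be a core of $V_{n_1}(a,k)$. Fixing the last five coordinates to be $y\in(F^\times)^5$ gives a copy of $V_{n_0}(a\prod y_j,\,k-\sum y_j^2)$, with its chosen core $\cC_y$. Let $\cL(a,k)$ be the union of those $\cC_y$ which have at least half of their points in $\cC$. Only a proportion $O(\delta)$ of the $y$ is rejected. By \eqref{equi} and \eqref{avg}, $\cL(a,k)$ omits a proportion $O(\delta)$ of each level set $P=t\ne0$.

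This set is linked. Given $A$, we may assume that it contains at most half of $\cC$, so that $|A\cap\cC|\ll|\partial A|$. If $A$ contains at most three quarters of a retained $\cC_y$, then $|A\cap\cC_y|$ is bounded by a constant times the number of edges of $\partial A$ inside $\cC_y$. Otherwise $|A\cap\cC_y|\le4|A\cap\cC_y\cap\cC|$. Summing over $y$ gives $|A\cap\cL(a,k)|\ll|\partial A|$.

Now let $n\ge25000$, and let $B$ be a set of $n_1$ indices. Each $y\in(F^\times)^{B^c}$ determines a fibre of $V$ which is a Markoff--Hurwitz graph in $n_1$ variables. Let $\cL_y$ be the linked set just constructed for its parameters. We claim that $\cL_B=\bigcup_y\cL_y$ is linked in $V$.

Given $A$, let $e(y)\in\{0,1\}$ be the majority value of $1_A$ on $\cL_y$. The points of the sets $\cL_y$ at which $1_A\ne e(y)$ number $O(|\partial A|)$ in all. Call $y$ and $y'$ adjacent if they differ in just one coordinate $i$, where their values $\xi,\eta$ satisfy $\xi+\eta\ne0$. By \eqref{flip}, $\sigma_i$ then matches the level set $P=\xi(\xi+\eta)$ of one fibre with the level set $P=\eta(\xi+\eta)$ of the other. So there are $\gg q^{n_1-2}$ edges between $\cL_y$ and $\cL_{y'}$. If $e(y)\ne e(y')$, each of them lies in $\partial A$ or ends at one of the points just counted. The number of adjacent pairs with $e(y)\ne e(y')$ is therefore $O(q^{2-n_1}|\partial A|)$.

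The adjacency graph is a Cartesian power of the complete graph on $F^\times$ with a perfect matching removed. Its Laplacian has spectral gap at least $q-3$. So $e$ is constant outside $O(q^{1-n_1}|\partial A|)$ values of $y$. Each fibre has $O(q^{n_1-1})$ points, and the claim follows.

Take $J=\lfloor(n-5)/n_1\rfloor\ge n/50000$ disjoint sets $B$, and let $\cL$ be the union of the corresponding $\cL_B$. On the level set $P=t\ne0$, membership in $\cL_B$ depends only on $z=x_B$, because the parameters of the fibre are $t/\prod z_j$ and $\sum z_j^2-t$. It fails for a proportion $O(\delta)$ of the $z\in(F^\times)^B$. So by \eqref{equi2}
\[
|V^*\setminus\cL|\ll\delta^Jq^{n-1}.
\]

Let $A\subset V'$ with $|A|\le|V'|/2$. Each $\cL_B$ is linked and has $(1-o(1))|V'|$ elements, so $|A\cap\cL|\ll|\partial A|$. If $x\in A$ has $x_i=0$, then $\sigma_ix\in V^*$, and either this point is in $A$ or the edge leading to it is in $\partial A$. Altogether
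\[
|A|\ll|\partial A|+\delta^Jq^{n-1},\qquad\delta^J\le q^{-8cn}.
\]
For large $q$ it follows that $|\partial A|\gg|A|$ whenever $|V'|^{1-c}\le|A|\le|V'|/2$. The extraction at the beginning of this section, applied to $V'$ with $L=|V'|^{1-c}$, completes the proof. \qed

\end{document}
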